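# MIXED-RATES ASYMPTOTICS FOR TUKEY'S MEDIAN

Claude

*Autonomous unpublished manuscript*

The limiting distribution of Tukey's halfspace median is derived, in every dimension and without symmetry assumptions, for an open and dense set of smooth densities. The estimator splits into two asymptotically independent components. One is asymptotically normal at the rate $n^{-1/2}$, and the other converges at the exact rate $n^{-1/3}$. In every dimension $d\ge3$ the slow component is present on an open set of densities that comes arbitrarily close to the normal density, so the median is not root-$n$ consistent there. Its worst-case rate near the normal density is $n^{-1/4}$, and no estimator of the population median does better. The analysis separates differently scaled parts of the empirical depth. A mixture of three normal distributions serves as an example.

**1. Introduction.** Consider $n$ independent observations from a distribution $P$ on $\mathbb R^d$, $d\ge2$, with empirical measure $P_n$. For $u\neq0$, let $H(x,u)$ be the halfspace $\{y:u'(y-x)\ge0\}$. The population and empirical *depths* of a point $x$ are

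$$D(x)=\inf_{|u|=1}PH(x,u),\qquad D_n(x)=\inf_{|u|=1}P_nH(x,u).$$

A maximizer $\theta_n$ of $D_n$ is the multivariate median of Tukey [17] and Donoho and Gasko [5]. It estimates the maximizer $\theta$ of $D$.

Nolan [12] and Bai and He [1] obtained the limit of $n^{1/2}(\theta_n-\theta)$ under symmetry, and Massé [9] extended the root-$n$ theorem to a class of asymmetric distributions. The more recent bounds of Chen, Gao and Ren [4], Minsker and Shen [10] and Bočinec and Nagy [2] concern symmetric models, possibly contaminated. The mechanism behind the root-$n$ rate is that $D$ falls off linearly from its peak. The behavior of $\theta_n$ for a general smooth distribution, including the question of whether it is root-$n$ consistent, appears to have remained open. This paper finds the limit for a generic smooth density and answers the question in the negative.

Suppose that the infimum defining $D(\theta)$ is attained at the directions $u_1,\dots,u_m$. If they span a proper subspace $L$, then moving $\theta$ along $L^\perp$ leaves the $m$ minimal halfspaces unchanged. Depth is lost only by tilting them, and the loss is quadratic. Patáková, Tancer and Wagner [13] discovered, for convex bodies, that a deepest point can have fewer than $d+1$ minimal directions. It is shown below that every $m$ from $3$ to $d+1$ is stable under perturbation of the density.

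The statistical analysis follows the idea of Radchenko [14]: decompose the localized criterion into parts with different rescalings, and let the smaller part determine the component that the larger part cannot see. For $s\in L$ and $t\in L^\perp$, the decomposition here is

$$D_n(\theta+n^{-1/2}s+n^{-1/3}t)-D(\theta)=\min_{j\le m}\big\{n^{-1/2}[Z_{nj}-\ell_j(s)]+n^{-2/3}g_{nj}(s,t)\big\},$$

with linear forms $\ell_j$. Each $g_{nj}$ is the optimal value of a cube root problem, in the sense of Kim and Pollard [8], for the tilt of the $j$th halfspace. The outer minimum prevents a direct use of the theorem in [14], and it changes the form of the second step.

Section 2 gives a limit theorem for criteria of this form. Section 3 determines the worst-case rate of the median. Section 4 contains the main results, and Section 5 works out an example. The general statements are proved in Section 6.

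Sets are identified with their indicators. Write $S$ for the unit sphere, $F(x,u)$ for $PH(x,u)$, and $U(x)$ for the set of *minimal directions* at $x$, that is, the minimizers of $F(x,\cdot)$ on $S$. Call $u\in U(x)$ *nondegenerate* if $w\mapsto F(x,u+w)$, $w\in u^\perp$, has a positive definite Hessian at zero. Throughout, $\theta_n$ is an arbitrary maximizer of $D_n$. The symbol $\rightsquigarrow$ denotes weak convergence as in [19], with uniform convergence on compacta for locally bounded random functions. Probabilities are outer probabilities where necessary. Both $D$ and $D_n$ are *quasi-concave*, meaning that their upper level sets are convex, because a halfspace that contains a point of a segment contains one of its endpoints.

**2. Limiting distribution.** Fix $m\ge2$ and positive weights $\lambda_1,\dots,\lambda_m$ that add up to one. For $z\in\mathbb R^m$ write $\bar z=\sum_j\lambda_jz_j$. Let $\ell_1,\dots,\ell_m$ be linear forms that span the dual of $\mathbb R^{m-1}$ and satisfy $\sum_j\lambda_j\ell_j=0$. Then $s\mapsto(\ell_j(s))_{j\le m}$ is a bijection from $\mathbb R^{m-1}$ onto $\{z:\bar z=0\}$.

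THEOREM 1. *Let $(s_n,t_n)$ maximize a random quasi-concave function $M_n$ on $\mathbb R^{m-1}\times\mathbb R^k$, where $k\ge0$. Assume that:*

(i) $M_n(s,t)=\min_j\{\alpha_n[Z_{nj}-\ell_j(s)]+\beta_ng_{nj}(s,t)\}$ *for positive numbers with $\beta_n/\alpha_n\to0$;*

(ii) $(Z_n,g_{n1},\dots,g_{nm})\rightsquigarrow(Z,g_1,\dots,g_m)$, *where the $g_j$ have continuous paths that depend on $t$ only;*

(iii) $g=\sum_j\lambda_jg_j$ *has, almost surely, a unique maximizer $t^*$.*

*Then $(s_n,t_n)\rightsquigarrow(s^*,t^*)$, where $s^*$ solves $\ell_j(s^*)=Z_j-\bar Z$ for all $j$.*

REMARK. Freezing $s$ at the maximizer of the leading part of $M_n$ would leave $\min_jg_j(t)$ for the second step, which is the wrong function. All $m$ leading terms tie at that point, and a displacement of order $\beta_n/\alpha_n$ in $s$ equalizes the second-order terms. This is why their weighted average appears. No tightness assumption is needed, because quasi-concavity localizes the maximizer, much as convexity does in Hjort and Pollard [7].

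**3. Rates of convergence.** For a continuously differentiable function $q$ on $\mathbb R^d$, put

$$\|q\|=\sup_x\,(1+|x|)^{d+2}\big(|q(x)|+|\nabla q(x)|\big).$$

Let $\mathcal P$ be the set of everywhere positive, continuously differentiable probability densities of finite norm, with the metric $\|p-\tilde p\|$. It contains all finite mixtures of nonsingular normal densities. Call $p\in\mathcal P$ *halfspace symmetric* if its maximal depth is $1/2$. In that case every direction is minimal at the median, because $F(x,u)+F(x,-u)=1$.

Part (a) of the next lemma is classical; see Rousseeuw and Ruts [15] and the survey [11].

LEMMA 1. (a) *For $p\in\mathcal P$, a point $x$ maximizes $D$ if and only if $0\in\operatorname{conv}U(x)$.*

(b) *Each $p\in\mathcal P$ has a unique median $\theta=\theta(p)$. Each $p_0\in\mathcal P$ has a neighborhood on which, for some $c>0$,*

$$D(x)\le D(\theta)-c\min(|x-\theta|^2,1)\qquad\text{for all }x.\tag{1}$$

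The rate that follows from this quadratic bound cannot be improved.

THEOREM 2. (a) *Each $p_0\in\mathcal P$ has a neighborhood $\mathcal V$ such that*

$$\lim_{K\to\infty}\limsup_{n\to\infty}\ \sup_{p\in\mathcal V}\mathbb P_p\{|\theta_n-\theta(p)|>Kn^{-1/4}\}=0.$$

(b) *Let $d\ge3$, and let $\mathcal V$ be any neighborhood of a halfspace symmetric $p_0\in\mathcal P$. Then*

$$\liminf_{n\to\infty}\ \inf_{T_n}\ \sup_{p\in\mathcal V}\mathbb P_p\{|T_n-\theta(p)|\ge\tfrac12n^{-1/4}\}>0,$$

*where the infimum is over all estimators.*

The lower bound is not caused by roughness of the densities. It already holds within a two-parameter family of infinitely differentiable, compactly supported perturbations of a single density.

**4. Regular densities.** The limit theorem holds for the following densities.

DEFINITION 1. A density $p\in\mathcal P$ with median $\theta$ is *regular* if every direction in $U(\theta)$ is nondegenerate and no proper subset of $U(\theta)$ has the origin in its convex hull. Write $\mathcal P_m$ for the set of regular densities with $m$ minimal directions at the median.

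By Lemma 1(a) and Carathéodory's theorem, the minimal directions $u_1,\dots,u_m$ of a regular density are the vertices of a simplex with the origin in its relative interior. They span a subspace $L$ of dimension $m-1$. No two are antipodal, for otherwise $D(\theta)=1/2$ and $U(\theta)=S$. Hence $3\le m\le d+1$.

THEOREM 3. *Each of the sets $\mathcal P_3,\dots,\mathcal P_{d+1}$ is open, and their union is dense in $\mathcal P$. Every halfspace symmetric density in $\mathcal P$ lies in the closure of each of these sets.*

Fix $p\in\mathcal P_m$ and write $H_j=H(\theta,u_j)$. Define

$$f_j=\int_{u_j^\perp}p(\theta+y)\,dy,\qquad A_j=-\int_{u_j^\perp}yy'\,[u_j'\nabla p(\theta+y)]\,dy.\tag{2}$$

The operator $A_j$ on $u_j^\perp$ is the Hessian in the definition of nondegeneracy, so it is positive definite. There are unique positive weights with $\sum_j\lambda_j=1$ and $\sum_j\lambda_jf_ju_j=0$.

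Let $Z,W_1,\dots,W_m$ be independent and centered Gaussian. Here $Z$ is a vector with $\operatorname{cov}(Z_j,Z_k)=P(H_j\cap H_k)-D(\theta)^2$, and $W_j$ is a continuous process on $u_j^\perp$ with $W_j(0)=0$ and

$$\mathbb E[W_j(v)-W_j(\tilde v)]^2=\int_{u_j^\perp}|(v-\tilde v)'y|\,p(\theta+y)\,dy.$$

For $t\in L^\perp$, set

$$g_j(t)=\min_{v\in u_j^\perp}\big[\tfrac12v'A_jv-f_jv't+W_j(v)\big],\qquad g=\sum_j\lambda_jg_j.\tag{3}$$

THEOREM 4. *Let $p\in\mathcal P_m$, and let $\Pi$ be the orthogonal projection onto $L$. Then $g$ has, almost surely, a unique maximizer $t^*$, and*

$$\big(n^{1/2}\,\Pi(\theta_n-\theta),\ n^{1/3}(I-\Pi)(\theta_n-\theta)\big)\rightsquigarrow(s^*,t^*),$$

*where $s^*\in L$ solves $f_ju_j's^*=Z_j-\bar Z$ for all $j$. The vector $s^*$ has a nondegenerate normal distribution on $L$ and is independent of $t^*$. If $m\le d$, the distribution of $t^*$ is equivalent to Lebesgue measure on $L^\perp$.*

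For $m=d+1$ the second component is absent. This is the linear peak of the existing root-$n$ theory, and no novelty is claimed for that case. It is the only regular case in the plane.

For $m\le d$ and every vector $e\notin L$, the sequence $n^{1/3}e'(\theta_n-\theta)$ has an absolutely continuous limit. In particular, $n^{1/2}|\theta_n-\theta|\to\infty$ in probability. By Theorem 3, when $d\ge3$ this happens on an open set of densities whose closure contains every nonsingular normal density. The nonregular densities form a nowhere dense set, which includes the symmetric ones, and for them this paper provides only the bound of Theorem 2.

**5. Example: three normal clusters.** Let $e_1,e_2,e_3$ be unit vectors that add up to zero and lie in the plane of the first two coordinates. For $a>0$ take

$$P=\tfrac13\sum_{k=1}^3N(ae_k,I_d).$$

Write $\Phi$ and $\varphi$ for the standard normal distribution function and density. For $u\in S$,

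$$F(0,u)=\tfrac13\sum_k\Phi(z_k),\qquad z_k=au'e_k.$$

Let the projection of $au$ on the plane have length $r$ and make the angle $\omega$ with $e_1$. The $z_k$ are the roots of $z^3-\frac34r^2z-\tau$, where $\tau=\frac14r^3\cos3\omega$.

Fix $r>0$. When $|\cos3\omega|<1$ the roots are distinct, and

$$\frac{d}{d\tau}\sum_k\Phi(z_k)=\sum_k\frac{\varphi(z_k)}{\prod_{l\ne k}(z_k-z_l)}.$$

The right-hand side is a second divided difference of $\varphi$. The roots add up to zero, so the middle one has the smallest absolute value and the largest value of $\varphi$. The divided difference is therefore negative. Deduce that

$$F(0,u)\ge\tfrac13[\Phi(r)+2\Phi(-r/2)],$$

with equality only for $\cos3\omega=1$. This bound is strictly decreasing in $r\in[0,a]$. Thus $U(0)=\{e_1,e_2,e_3\}$, and $\theta=0$ by Lemma 1(a).

If $b_j$ is a unit vector in the plane orthogonal to $e_j$, formula (2) gives

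$$A_j=\tfrac a3[\varphi(a/2)-\varphi(a)]\,I+\tfrac{a^3}4\varphi(a/2)\,b_jb_j',$$

which is positive definite. Conclude that the density belongs to $\mathcal P_3$ for every $a>0$.

The first two coordinates of $\theta_n$ are asymptotically normal at the rate $n^{-1/2}$. Each of the other $d-2$ coordinates converges at the exact rate $n^{-1/3}$, although the corresponding coordinates of the observations are standard normal and independent of everything else. By Theorem 3, the cube root rate survives all small changes of the weights, centers and covariance matrices.

**6. Proofs.**

6.1. *Proof of Theorem 1.* First consider deterministic sequences for which the convergence in (ii) holds and the limit satisfies (iii). Define $\sigma_n$ by

$$\ell_j(\sigma_n)=Z_{nj}-\bar Z_n+(\beta_n/\alpha_n)[g_j(t^*)-g(t^*)],\qquad j\le m.$$

The right-hand sides have weighted average zero, so $\sigma_n$ exists, and $\sigma_n\to s^*$. Substitution into (i) gives

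$$M_n(\sigma_n,t^*)=\alpha_n\bar Z_n+\beta_n[g(t^*)+o(1)].\tag{4}$$

Fix $\varepsilon>0$ and let $Q=\{|s-s^*|\le\varepsilon,\ |t-t^*|\le\varepsilon\}$. Bounding the minimum in (i) by the weighted average yields

$$M_n(s,t)\le\alpha_n\bar Z_n+\beta_n[g(t)+o(1)]$$

uniformly on $Q$. On the face $|t-t^*|=\varepsilon$ this is eventually smaller than (4), by (iii) and continuity. Also, uniformly on $Q$,

$$\alpha_n^{-1}M_n(s,t)\to\bar Z-\max_j\ell_j(s-s^*).$$

For $s\ne s^*$ the numbers $\ell_j(s-s^*)$ are not all zero and have weighted average zero, so their maximum is positive. Hence $M_n$ is eventually smaller than (4) on the face $|s-s^*|=\varepsilon$ as well.

A maximizer outside $Q$ could be joined to $(\sigma_n,t^*)$ by a segment. By quasi-concavity, $M_n$ would be at least (4) where the segment meets the boundary of $Q$, which is impossible. Thus the whole set of maximizers shrinks to $(s^*,t^*)$. The same argument applies along any subsequence.

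The extended continuous mapping theorem ([19], Theorem 1.11.1) transfers such deterministic convergence to weak convergence when the limit is separable. Apply it to the map that sends $(Z_n,g_{n1},\dots,g_{nm})$ to one chosen maximizer together with the diameter of the set of maximizers, truncated at one. □

6.2. *Proofs of the results in Section 3.* Translations replace $\|\cdot\|$ by equivalent norms, uniformly over bounded shifts. They are used below without comment.

For $u\in S$, $w\in u^\perp$ and $r\in\mathbb R$, define

$$\Psi_u(w,r)=P\{x:(u+w)'x\ge r\}=\int_{u^\perp}\int_{r-w'y}^\infty p(zu+y)\,dz\,dy.$$

Note that $F(x,u+w)=\Psi_u(w,(u+w)'x)$.

LEMMA 2. *The function $\Psi_u$ is twice continuously differentiable, with first and second derivatives bounded by $C\|p\|$, where $C$ depends only on $d$. The map $(p,x)\mapsto F(x,\cdot)$ is continuous from $\mathcal P\times\mathbb R^d$ to $C^2(S)$.*

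PROOF. Differentiation under the integral sign gives

$$\partial_r\Psi_u=-\int_{u^\perp}p\big((r-w'y)u+y\big)\,dy,\qquad\nabla_w\Psi_u=\int_{u^\perp}y\,p\big((r-w'y)u+y\big)\,dy.\tag{5}$$

The second derivatives are integrals of $u'\nabla p$ against polynomials in $y$ of degree at most two. In particular, the Hessian in $w$ at the origin is given by (2). Since $|zu+y|\ge|y|$, all the integrands are dominated by $\|p\|(1+|y|)^{-d}$, which is integrable on $u^\perp$. This justifies the differentiation and proves the bounds and the continuity. The bounds are valid for signed $p$, so linearity gives continuity in $p$. □

The next lemma allows the function $F(0,\cdot)$ to be perturbed at will.

LEMMA 3. (a) *For each odd $h\in C^\infty(S)$ there is an odd, compactly supported $q\in C^\infty(\mathbb R^d)$ with $\int_{H(0,u)}q=h(u)$ for all $u\in S$.*

(b) *Let $p\in\mathcal P$, and let $u_1,\dots,u_k$ be distinct elements of $U(0)$, no two of them antipodal. There are densities in $\mathcal P$, arbitrarily close to $p$, for which $U(0)=\{u_1,\dots,u_k\}$ and all these directions are nondegenerate.*

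PROOF. The hemispherical transform, which sends $\gamma$ to the function $u\mapsto\int_S1\{u'v\ge0\}\gamma(v)\,dv$, is a bijection of the space of odd $C^\infty$ functions on $S$; see Rubin [16]. (Its eigenvalues on the odd spherical harmonics are nonzero and decay polynomially.) Let $\gamma$ be the preimage of $h$. Put $q(y)=\gamma(y/|y|)\chi(|y|)$, where $\chi$ is smooth, supported in $[1,2]$, and $\int\chi(r)r^{d-1}dr=1$. This proves (a).

For (b), choose a smooth $b:S\to[0,1]$ whose support is disjoint from its own reflection. Require that $b$ equal one exactly at the $u_j$ and have negative definite Hessians there. Apply (a) to $h(u)=b(-u)-b(u)$. Since $q$ is odd and compactly supported, $p+\varepsilon q\in\mathcal P$ for small $\varepsilon>0$. The new function $F(0,\cdot)+\varepsilon h$ is at least $D(0)-\varepsilon$, with equality exactly at the $u_j$. At each $u_j$ its Hessian is the sum of a nonnegative definite and a positive definite operator. □

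PROOF OF LEMMA 1. The function $D$ is continuous, positive and vanishes at infinity, so it attains its maximum.

Suppose that $0\in\operatorname{conv}U(x)$. For every $\tilde x$, some $u\in U(x)$ has $u'(\tilde x-x)\ge0$. Then $H(\tilde x,u)\subset H(x,u)$, and $D(\tilde x)\le D(x)$.

Suppose that $0\notin\operatorname{conv}U(x)$. There is a vector $e$ with $u'e<0$ on a compact neighborhood of $U(x)$. Replacing $x$ by $x+\varepsilon e$ strictly increases $F$ on that neighborhood. Outside it, $F(x,\cdot)$ is bounded away from $D(x)$. Hence $D(x+\varepsilon e)>D(x)$ for small $\varepsilon>0$. This proves (a).

The depths of $p$ and $p_0$ differ by at most $\int|p-p_0|$. Thus, on a small neighborhood of $p_0$, all medians stay in a fixed ball, and the densities are uniformly bounded below on any fixed larger ball. Take a median of $p$ and move it to the origin. By (5), there is a $\kappa>0$, uniform over the neighborhood, such that $\partial_r\Psi_u\le-\kappa$ for $|w|\le1$ and $0\le r\le2$.

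Given $|x|\le1$, use (a) to choose $u\in U(0)$ with $u'x\ge0$, and write $x_\perp=x-(u'x)u$. Minimality of $u$ gives $\nabla_w\Psi_u(0,0)=0$, so $\Psi_u(w,0)\le D(0)+C|w|^2$ by Lemma 2. Take $w=\varepsilon x_\perp$ with $\varepsilon=\min(1,\kappa/(2C))$. Then

$$D(x)\le\Psi_u(w,u'x+\varepsilon|x_\perp|^2)\le D(0)+C\varepsilon^2|x_\perp|^2-\kappa(u'x+\varepsilon|x_\perp|^2)\le D(0)-\tfrac12\kappa\varepsilon|x|^2,$$

where the last step uses $u'x\ge(u'x)^2$. Quasi-concavity extends (1) to $|x|>1$. Uniqueness follows. □

PROOF OF THEOREM 2. Let $\Delta_n$ be the supremum of $|P_nH-PH|$ over all halfspaces. These form a Vapnik–Červonenkis class, so $\mathbb E\Delta_n\le Cn^{-1/2}$ uniformly in $P$. Since $D(\theta_n)\ge D(\theta)-2\Delta_n$, bound (1) gives

$$\min(|\theta_n-\theta|^2,1)\le2\Delta_n/c.\tag{6}$$

This proves (a).

For (b), put the median of $p_0$ at the origin and take $\mathcal V$ to be open. In a two-dimensional subspace, let $u_1,u_2,u_3$ be unit vectors that add up to zero, and obtain $u_4,u_5,u_6$ by rotating them through $\pi/6$. The twelve vectors $\pm u_j$ are distinct. Let $e$ be a unit vector orthogonal to all of them. Lemma 3(b) provides $p_*\in\mathcal V$ whose minimal directions at the origin are exactly $u_1,\dots,u_6$, all nondegenerate. Write $D_*$ for the depth of the origin under $p_*$, and $f_j=\int_{u_j^\perp}p_*$.

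Choose odd smooth functions $h_1,h_2$ on $S$ as follows. Near $u_1,u_2,u_3$, let $h_1=0$ and $h_2=-1$. At the point $(u_j+w)/|u_j+w|$, for $j\ge4$ and small $w\in u_j^\perp$, let $h_1=f_je'w$ and $h_2=1$. Let $q_1,q_2$ correspond to them by Lemma 3(a). For small $\eta$ and $\xi$, the density

$$p_{\eta,\xi}=p_*+\eta q_1+\xi q_2$$

belongs to $\mathcal V$. Odd perturbations do not change the $f_j$.

Let $x\in\{0,\eta e\}$, so that $x\perp u_j$ for all $j$. By (5), the function $w\mapsto F(x,u_j+w)$ computed under $p_{\eta,\xi}$ has at $w=0$

$$\text{value }D_*-\xi\text{ and gradient }-f_jx\quad(j\le3),$$
$$\text{value }D_*+\xi\text{ and gradient }f_j(\eta e-x)\quad(j\ge4).$$

By Lemma 2 there are $\delta,\kappa>0$ such that, for all small $\eta$ and $\xi$, the Hessians of these six functions are at least $\kappa I$ on $|w|\le\delta$. Outside the six corresponding caps, $F(x,\cdot)$ exceeds $D_*$ by a fixed amount. Put $C_0=\max_jf_j^2/\kappa$. The minimum over the $j$th cap is at least the value at $u_j$ minus $C_0\eta^2/2$, and it is attained only at $u_j$ if the gradient there vanishes.

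For $\xi=C_0\eta^2$ it follows that $U(0)=\{u_1,u_2,u_3\}$, so the median is $0$ by Lemma 1(a). For $\xi=-C_0\eta^2$ it follows that $U(\eta e)=\{u_4,u_5,u_6\}$, so the median is $\eta e$.

The two densities differ by $2C_0\eta^2q_2$ and are bounded below on the support of $q_2$. Their $\chi^2$ divergence is therefore $O(\eta^4)$. With $\eta=n^{-1/4}$, the Kullback–Leibler divergence between the two laws of the sample stays bounded, and so the sum of the error probabilities of any test between them is bounded away from zero. An estimator within distance less than $\eta/2$ of the median identifies the correct law. This proves (b). □

6.3. *Proof of Theorem 3.* Let $p\in\mathcal P_m$ and $p_k\to p$. The argument leading to (6), with $\int|p_k-p|$ in place of $\Delta_n$, shows that the medians $\theta(p_k)$ converge to $\theta$. By Lemma 2, the functions $F_k(\theta(p_k),\cdot)$ converge to $F(\theta,\cdot)$ in $C^2(S)$.

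For large $k$, every minimal direction of $p_k$ at its median thus lies in one of $m$ arbitrarily small caps around the $u_j$. In the coordinate $w$, the Hessian is positive definite throughout each cap. Hence each cap contains at most one minimal direction, and that direction is nondegenerate.

If the caps are small, no choice of one point from each of fewer than $m$ caps has the origin in its convex hull. By Lemma 1(a), every cap must contain a minimal direction, and $p_k\in\mathcal P_m$. Thus $\mathcal P_m$ is open.

Now take any $p\in\mathcal P$, with median at the origin. If $D(0)<1/2$, then $U(0)$ contains no antipodal pair. Let $\{u_1,\dots,u_m\}$ be a smallest subset of $U(0)$ with the origin in its convex hull; then $3\le m\le d+1$. If $D(0)=1/2$, then $U(0)=S$. In this case take any $m\in\{3,\dots,d+1\}$, and let the $u_j$ be the vertices of a regular simplex centered at the origin in a subspace of dimension $m-1$.

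In both cases apply Lemma 3(b). By Lemma 1(a), the resulting densities have median zero, and so they belong to $\mathcal P_m$. □

6.4. *Proof of Theorem 4.* Assume that $\theta=0$. Begin with the limit process. The shift used below for uniqueness is familiar from Groeneboom [6], and Cameron–Martin shifts are used to study distributions of maximizers by Cattaneo, Cox, Jansson and Nagasawa [3].

LEMMA 4. *Almost surely, the $g_j$ are finite and concave, and $g$ has a unique maximizer $t^*$. If $m\le d$, the distribution of $t^*$ is equivalent to Lebesgue measure on $L^\perp$.*

PROOF. The process $W_j(c\,\cdot)$ has the law of $c^{1/2}W_j$, so $\mathbb E\sup_{|v|\le R}|W_j(v)|=CR^{1/2}$. The Borel–Cantelli lemma along dyadic radii gives $W_j(v)=o(|v|)$ at infinity, almost surely. Thus the minimum in (3) is attained, within a ball that can be chosen uniformly for bounded $t$. As a minimum of affine functions, $g_j$ is concave, and hence continuous. The choice $v=f_jA_j^{-1}t$ shows that $g(t)\le-c|t|^2+o(|t|)$ for some $c>0$, so a maximizer exists. Assume from now on that $m\le d$.

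*Uniqueness.* Define a positive definite operator $B$ on $L^\perp$ by $t'Bt=\sum_j\lambda_jf_j^2\,t'A_j^{-1}t$. Given $t_0\in L^\perp$, replace $v$ in (3) by $v+v_j$, where $v_j=f_jA_j^{-1}t_0$. This gives

$$g(t+t_0)=\tilde g(t)-t'Bt_0+\text{a term free of }t,$$

where $\tilde g$ is built from the processes $W_j(v_j+\cdot)-W_j(v_j)$. These have the same joint law as the $W_j$. Consequently, the probability that $g(t)-t'y$ has more than one maximizer does not depend on $y\in L^\perp$.

For each path, the finite convex function $y\mapsto\max_t[g(t)-t'y]$ is differentiable almost everywhere. The maximizer is unique at each point of differentiability, since every maximizer $t$ supplies the subgradient $-t$. By Fubini's theorem, the common probability is zero.

*Equivalence.* Represent $W_j(v)$ as the integral of $1\{\tau<v'y\}-1\{\tau<0\}$ against a white noise on $u_j^\perp\times\mathbb R$ with intensity $p(y)\,dy\,d\tau$. Fix $t_0\in L^\perp$ and $R>0$. Let $b_j\in u_j^\perp$ solve

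$$\int_{u_j^\perp}1\{|y|\le1\}\,yy'b_j\,p(y)\,dy=f_jt_0.$$

Shift the white noise by the square-integrable function $b_j'y\,1\{|y|\le1,|\tau|\le R\}$. This adds to $W_j$ a function $h_j^R$ with

$$h_j^R(v)=f_jt_0'v\quad\text{for }|v|\le R,\qquad|h_j^R(v)|\le C|v|\quad\text{for all }v,$$

where $C$ does not depend on $R$. By the Cameron–Martin theorem, the shifted processes have a joint law equivalent to the original one.

Let $g^R$ be built from the shifted processes. For $|t-t^*-t_0|\le1$, the minima defining $g^R(t)$ and $g(t-t_0)$ are attained in a random ball that does not depend on $R$. Once $R$ exceeds its radius, $g^R(t)=g(t-t_0)$ for all such $t$. By concavity, $t^*+t_0$ is then the unique maximizer of $g^R$.

Let $R\to\infty$ through the integers, and deduce that $\mathbb P\{t^*\in E\}=0$ implies $\mathbb P\{t^*+t_0\in E\}=0$. The Borel null sets of $t^*$ are therefore invariant under translation. Since $\int\mathbb P\{t^*+t_0\in E\}\,dt_0$ is the Lebesgue measure of $E$, they are exactly the Lebesgue null sets. □

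PROOF OF THEOREM 4. Let $S_j$ be the closed set of points of $S$ that are at least as close to $u_j$ as to any other $u_k$. For $s\in L$ and $t\in L^\perp$, write $x=n^{-1/2}s+n^{-1/3}t$, and define

$$Z_{nj}=n^{1/2}(P_n-P)H_j,\qquad g_{nj}(s,t)=n^{2/3}\Big[\inf_{u\in S_j}P_nH(x,u)-P_nH_j+f_ju_j'x\Big].$$

Because $u_j'x=n^{-1/2}u_j's$, the quasi-concave function $M_n(s,t)=D_n(x)-D(0)$ satisfies condition (i) of Theorem 1 exactly, with $\alpha_n=n^{-1/2}$, $\beta_n=n^{-2/3}$ and $\ell_j(s)=f_ju_j's$. Lemma 4 supplies condition (iii). Condition (ii) is verified in three steps.

*Step 1: the local empirical processes.* For $w\in u_j^\perp$, let $J_j(w,r)$ be the indicator of $\{y:(u_j+w)'y\ge r\}$ minus that of $H_j$. These functions form a Vapnik–Červonenkis subgraph class. For $|(w,r)|\le R$ they have the envelope

$$E_j(R)=\{zu_j+y:\ y\in u_j^\perp,\ |z|\le R(1+|y|)\},$$

and $PE_j(R)\le CR$. Under these two conditions, Lemma 4.1 of Kim and Pollard [8] states that for each $\varepsilon>0$,

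$$|(P_n-P)J_j(w,r)|\le\varepsilon(|w|^2+r^2)+O_p(n^{-2/3}),\tag{7}$$

uniformly over a fixed neighborhood of the origin.

Define

$$W_{nj}(v,\rho)=n^{2/3}(P_n-P)J_j(n^{-1/3}v,n^{-1/3}\rho).$$

This is the empirical process $n^{1/2}(P_n-P)$ indexed by the functions $n^{1/6}J_j(n^{-1/3}v,n^{-1/3}\rho)$. On compacta, their envelopes have bounded second moments and are bounded by $n^{1/6}$, which gives the Lindeberg condition. Their means are $O(n^{-1/6})$.

Integrating first along $u_j$ shows that the squared $L_2(P)$ distance between two of these functions is at most $C(|v-\tilde v|+|\rho-\tilde\rho|)$. By dominated convergence, it tends to

$$\int_{u_j^\perp}|(v-\tilde v)'y-(\rho-\tilde\rho)|\,p(y)\,dy.$$

Together with the uniform entropy bound for the class, these are the hypotheses of the central limit theorem for changing classes ([18], Theorem 19.28). Hence $W_{nj}$ converges to a continuous Gaussian process whose restriction to $\rho=0$ is $W_j$.

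The covariance of $Z_{nk}$ and $W_{nj}(v,\rho)$ is $O(n^{-1/6})$. For $j\ne k$, the hyperplanes $u_j^\perp$ and $u_k^\perp$ are distinct, so $u_k'y\neq0$ for almost every $y\in u_j^\perp$. Dominated convergence then gives $P[E_j(R)\cap E_k(R)]=o(R)$ as $R\to0$, and the covariances between $W_{nj}$ and $W_{nk}$ tend to zero. The multivariate Lindeberg theorem and marginal tightness yield

$$\big(Z_n,W_{n1}(\cdot,0),\dots,W_{nm}(\cdot,0)\big)\rightsquigarrow(Z,W_1,\dots,W_m),\tag{8}$$

with independent limits.

*Step 2: the size of the tilt.* Fix $K$. All bounds below are uniform over $|s|,|t|\le K$. For $w\in u_j^\perp$ with $|w|\le\delta\le1$, put $r=u_j'x+w'x$ and

$$\Gamma_{nj}(w)=P_nH(x,u_j+w)-P_nH_j+f_ju_j'x.$$

Lemma 2 and the minimality of $u_j$ give

$$\Psi_{u_j}(w,r)=D(0)+\tfrac12w'A_jw-f_jr+o(|w|^2)+O(|r||w|+r^2).$$

Here $|r|\le Kn^{-1/2}+2Kn^{-1/3}|w|$, so the last term is $O(n^{-1/6})(|w|^2+n^{-2/3})$. Therefore

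$$\Gamma_{nj}(w)=\tfrac12w'A_jw-f_jw'x+(P_n-P)J_j(w,r)+o(|w|^2)+O(n^{-1/6})(|w|^2+n^{-2/3}).\tag{9}$$

Use the positive definiteness of $A_j$, the bounds $|x|+|r|=O(n^{-1/3})$, and (7) with a small $\varepsilon$. For a sufficiently small $\delta$ there is a $c>0$ such that

$$\Gamma_{nj}(w)\ge c|w|^2-O_p(n^{-2/3})\quad\text{for }|w|\le\delta,\qquad\Gamma_{nj}(0)=O_p(n^{-2/3}).\tag{10}$$

Take $\delta$ small enough for the cap $|w|\le\delta$ to lie in $S_j$. On the rest of $S_j$, the function $F(0,\cdot)$ is bounded away from $D(0)$. Since $\Delta_n\to0$ in probability and $x\to0$, those directions do not affect the infimum, with probability tending to one.

Define $g_{nj}^R(s,t)=\inf_{|v|\le R}n^{2/3}\Gamma_{nj}(n^{-1/3}v)$. It follows from (10) that

$$\lim_{R\to\infty}\limsup_{n\to\infty}\mathbb P\{g_{nj}\ne g_{nj}^R\text{ somewhere on }|s|,|t|\le K\}=0.\tag{11}$$

*Step 3: passage to the limit.* For $w=n^{-1/3}v$ with $|v|\le R$, note that $n^{1/3}r=O(n^{-1/6})$. Expansion (9) and the asymptotic equicontinuity of $W_{nj}$ give, uniformly,

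$$n^{2/3}\Gamma_{nj}(n^{-1/3}v)=\tfrac12v'A_jv-f_jv't+W_{nj}(v,0)+o_p(1).$$

Taking an infimum is continuous for the uniform norm. By (8), the $g_{nj}^R$ converge, jointly with $Z_n$, to the functions obtained by restricting the minima in (3) to $|v|\le R$. Almost surely, these coincide with the $g_j$ on $|t|\le K$ for all large $R$. Combine this with (11) to obtain condition (ii).

Theorem 1 now gives the stated convergence. The vectors $s^*$ and $t^*$ are independent because $Z$ is independent of the $W_j$.

Finally, the $H_j$ are bounded by distinct hyperplanes, and a combination $\sum_jc_jH_j$ jumps by $c_j$ across almost every point of the $j$th one. Since $p>0$, the combination has positive variance unless all the $c_j$ vanish. Thus $Z$ is nondegenerate. So is $s^*$, which is the image of $Z$ under a linear map onto $L$. □
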